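# Power-law roughness of the KPZ equation and superdiffusivity of directed polymers in dimensions 2+1 and 3+1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the KPZ equation at fixed coupling, with noise that is white in time and of finite range in space. We prove that its height fluctuations grow at least like a positive power of time, and that the associated directed polymer has wandering exponent strictly larger than 1/2. This holds at every coupling in space dimension two, and throughout the very strong disorder phase in space dimension three.

## 1. Introduction

Let $\xi$ be white noise on $\mathbb R\times\mathbb R^d$, with law $\mathbb P$ and time filtration $(\mathcal F_t)$. Let $\varphi\ge0$ be smooth and supported in the unit ball, with $\int\varphi=1$. Fix $\beta>0$ and put $\kappa=\beta^2\|\varphi\|_2^2$. The KPZ equation [KPZ] with flat initial data is
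$$\partial_th=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\,\varphi*\xi-\tfrac\kappa2,\qquad h(0,\cdot)=0. \tag{1}$$
For a Brownian motion $B$ started at $x$, with expectation $\mathbf E_x$, set
$$X_{s,t}(B)=\beta\int_s^t\!\!\int\varphi(B_r-y)\,\xi(dr,dy)-\tfrac\kappa2(t-s),\qquad Z_t=\mathbf E_0\,e^{X_{0,t}}.$$
Then $h(t,0)$ has the law of $\log Z_t$. The polymer measure is $\langle f\rangle_t=\mathbf E_0[fe^{X_{0,t}}]/Z_t$. The free energy is $F=\lim t^{-1}\mathbb E\log Z_t\le0$, and *very strong disorder* means $F<0$. Define
$$\sigma(t)=\mathbb E|h(t,0)-\mathbb Eh(t,0)|,\qquad m(s,t)=\mathbb E\langle|B_s|^2\rangle_t.$$

When $F<0$, it is predicted that $\sigma(t)\approx t^\chi$ with $\chi>0$, and that the path wanders a distance $t^\zeta$ with $\zeta>1/2$. We prove both strict inequalities for $d=2,3$.

**Theorem 1.** *There is an absolute constant $\chi_0>0$ with the following property. Let $d=2$ and $\beta>0$, or let $d=3$ and $F<0$ (which holds for all large $\beta$). Then, for all sufficiently large $t$:*

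*(a) $\sigma(t)\ge t^{\chi_0}$. In particular, $\operatorname{Var}h(t,0)\ge t^{2\chi_0}$.*

*(b) $\sup_{1\le s\le t}m(s,t)/s\ge t^{\chi_0}$.*

*(c) There is $u\in[1,t]$ with $\sup_{s\le u}m(s,u)\ge u\,t^{\chi_0}$. Consequently*
$$\zeta:=\limsup_{t\to\infty}\frac{\log\sup_{s\le t}m(s,t)}{2\log t}\ \ge\ \frac{1+\chi_0}2.$$

Our $\chi_0$ is extremely small, whereas simulations give $\chi\approx0.24$ for $d=2$. The proof does not cover $d\ge4$ or lattice polymers.

### Previous results

For $d=1$, the exponents $1/3$ and $2/3$ are known in solvable cases, for example [BQS]. For non-solvable Brownian polymers in $d=1$, one has $\zeta\ge3/5$ [Pet, BTV] and a power-law lower bound on the variance [CY].

In every dimension, Mejane [Me] proved $\zeta\le3/4$. The classical lower bound $\chi\ge(1-d\zeta)/2$ [WA, Pi] gives no positive exponent when $d\ge2$. Lacoin [L2] proved superdiffusivity in $d\ge2$ for noise with long-range correlations $|x|^{-\vartheta}$, $\vartheta<2$.

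For short-range noise in $d\ge2$ at fixed $\beta$, the known strong-disorder results concern localization [CH, CSY, BC], the free energy [L1, BCT, BN], and the critical point [JL]. See [Z] for a survey. The superdiffusive scale in [BCT] describes spatial averaging of $e^h$, rather than the path.

When $d=2$ and $\beta\to0$ in the critical window, the limits are the stochastic heat flow [CSZ] and the critical KPZ process [B+], whose small-scale variance is doubly logarithmic [GT, B+].

To my knowledge, neither $\chi>0$ nor $\zeta>1/2$ was known for (1) in any dimension $d\ge2$, at any $\beta$.

### Method

Our argument has a parallel in Clark's conditional Gaussian multiplicative chaos [C], which was carried over to the stochastic heat flow in [CT]. There, part of the disorder is absorbed into a random reference measure, over which the remaining noise acts as a chaos in the sense of [Sh]. That noise can then be given a Cameron–Martin shift *in a direction chosen by the reference measure* [C, Section 5]. We shift the noise after every integer time, in a direction chosen by the past. For smooth noise the conditional structure is elementary, so no theorem of [C] is needed.

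The main step is to find a good direction. Suppose that $\log Z_t-Ft$ stays below a tiny power of $T$ up to time $T$. Ignoring small powers of $T$, we argue as follows.

1. Every function with small range has many approximate record times.
2. At such times for the polymer's own energy, the backward partition function from the polymer's position keeps up with the rate $F$ on most time scales.
3. From a fixed position, this behavior has probability at most $1/T$. Otherwise, restarting the chaos at approximate records of $\log Z_t-Ft$ would create too many approximate points of increase.
4. Hence the past confines the polymer, for a time of order $T$, to a space-time set of volume $T^{d/2}$. Shifting the noise by $T^{-d/4}$ on this set is undetectable, but raises $\log Z_T$ by $T^{1-d/4}$. This is a contradiction if $d<4$.

Step 3 is reminiscent of Peres's count of points of increase [Per]. Step 4 is a coupling bound of the type used in [Ch].

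## 2. Preliminaries

From now on $d\in\{2,3\}$ and $F<0$. The appendix verifies $F<0$ in the cases claimed. Constants $c,C$ may depend on $d,\beta,\varphi$.

Let $p_t$ be the heat kernel, and define
$$\mathcal Z_{s,t}(x,y)=e^{-F(t-s)}p_{t-s}(y-x)\,\mathbf E\big[e^{X_{s,t}}\mid B_s=x,\,B_t=y\big].$$
A set in place of $x$ or $y$ means Lebesgue integration over that set. Put
$$H_t=\log\mathcal Z_{0,t}(0,\mathbb R^d)=\log Z_t-Ft,\qquad D(t)=-\mathbb EH_t,$$
$$J(t)=-\mathbb E\log\mathcal Z_{0,t}(0,0),\qquad J^*(t)=1+\sup_{1\le u\le t}|J(u)|.$$
We use four standard facts.

**(F1) Conditional chaos.** The kernels satisfy the Chapman–Kolmogorov equation, are independent over disjoint time intervals, and are invariant in law under translations and time reversal. If $\rho_u=e^{-H_u}\mathcal Z_{0,u}(0,\cdot)$ is the endpoint density, then
$$e^{H_{u+v}-H_u}=\int\rho_u(x)\,\mathcal Z_{u,u+v}(x,\mathbb R^d)\,dx. \tag{2}$$
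Given $\mathcal F_u$, this is the mass of a fresh chaos over paths started from $\rho_u$. The same holds at bounded integer-valued stopping times.

**(F2) Shear invariance.** For deterministic continuous $g$, the field $\xi(r,y+g(r))$ is again white noise. In particular,
$$\mathbb E\log\mathcal Z_{0,t}(0,x)=-J(t)-|x|^2/(2t).$$

**(F3) Crude bounds.** By Jensen's inequality in (2), $D$ is subadditive, so $0\le D(t)=o(t)$. Jensen's inequality and (F2) give $D(t)-C\le J(t)\le Ct$ for $t\ge1$. The function $\mathbb E\log Z_t$ is nonincreasing, so taking expectations in (1) shows that $\mathbb E|\nabla h|^2\le\kappa$ and that $D$ is Lipschitz. The Gaussian Poincaré inequality gives $\sigma(t)\le\sqrt{\kappa t}$.

**(F4) Unit-time regularity.** The field $W_s(x,y)=\mathcal Z_{s-1,s}(x,y)/p_1(y-x)$ is positive, continuous and stationary on $\mathbb R^{2d}$. The suprema of $W_s^{\pm1}$ over a unit cube have all moments. Indeed, given the centered bridge, $X_{s-1,s}$ is a smooth Gaussian field in $(x,y)$ whose law does not depend on the bridge, and Jensen's inequality applies. Summing over cubes gives
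$$\mathbb E\big[\sup_y\mathcal Z_{0,s}(0,y)\mid\mathcal F_{s-1}\big]\le Ce^{H_{s-1}}\qquad(s\ge1). \tag{3}$$

The next three lemmas compare $m$, $\sigma$ and $J$. The first is the usual shear argument, as in [Me]. The other two are in the spirit of [A] and [ADH].

**Lemma 2.** *For $0\le r<s\le t$, we have $\mathbb E\langle|B_s-B_r|^2\rangle_t\le C(s-r)(1+\sigma(t))$.*

*Proof.* Let $Y$ be a coordinate of $\pm(B_s-B_r)/\sqrt{s-r}$, and let $a>0$. By the Cameron–Martin formula for $B$ and (F2), $\langle e^{aY}\rangle_t=e^{a^2/2}Z_t'/Z_t$, where $Z_t'$ has the law of $Z_t$. Markov's inequality gives
$$\mathbb E\langle\mathbf 1_{Y>a}\rangle_t\le e^{-a^2/4}+2\,\mathbb P\big(|H_t-\mathbb EH_t|>a^2/8\big).$$
Integrate against $2a\,da$. ∎

**Lemma 3.** *For $u,v,w\ge1$,*
$$J(u+w)+D(v+w)\le D(u+v)+2J(w)+\frac{m(u,u+v)}w+C.$$

*Proof.* Let $t=u+v$, and let $\mu(x)=e^{-H_t}\mathcal Z_{0,u}(0,x)\mathcal Z_{u,t}(x,\mathbb R^d)$ be the density of $B_u$ under $\langle\cdot\rangle_t$.

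We first bound $\int\mu\log\mu$. Let $\langle\cdot\rangle^0$ be the polymer measure with the noise on $[u-1,u+1]$ removed. Under it, $B_u$ has density at most $1$. The measure $\langle\cdot\rangle_t$ is its reweighting by $e^X$, where the field $X=X_{u-1,u+1}$ is independent of $\langle\cdot\rangle^0$. Relative entropy decreases under projection and is bounded by the Rényi divergence of order two. Hence, by Jensen's inequality,
$$\mathbb E\int\mu\log\mu\le\mathbb E\log\langle e^{2X}\rangle^0-2\,\mathbb E\log\langle e^X\rangle^0\le4\kappa.$$

Now let $\tilde{\mathcal Z}$ be an independent copy of $\mathcal Z_{0,w}(0,\cdot)$. By Cauchy–Schwarz and Jensen,
$$\begin{aligned}\log\int\mathcal Z_{0,u}(0,\cdot)\tilde{\mathcal Z}+\log\int\tilde{\mathcal Z}\,\mathcal Z_{u,t}(\cdot,\mathbb R^d)&\ge H_t+2\log\int\tilde{\mathcal Z}\sqrt\mu\\&\ge H_t+2\int\mu\log\tilde{\mathcal Z}-\int\mu\log\mu.\end{aligned}$$
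By (F1), the left side has mean $-J(u+w)-D(v+w)$. By (F2), $\mathbb E\int\mu\log\tilde{\mathcal Z}=-J(w)-m(u,t)/(2w)$. ∎

**Lemma 4.** *For $v\ge1$, we have $\mathbb E|H_v|\le CJ^*(v^2)$.*

*Proof.* Put $u=v^2$. Let $U(x)$ and $V(x)$ be the averages over $y\in x+[0,1]^d$ of $\log\mathcal Z_{0,u}(0,y)$ and $\log\mathcal Z_{u,u+v}(y,\mathbb R^d)$, respectively.

By Jensen's inequality, $H_{u+v}-U(x)-V(x)$ and $H_u-U(x)$ are nonnegative. For $|x|=O(v)$, both have mean at most $CJ^*(u)$, by (F2) and (F3). Thus $V(x)$ is within $CJ^*(u)$ of $H_{u+v}-H_u$ in $L^1$. It follows that
$$\mathbb E|V(x)-V(0)|\le CJ^*(u). \tag{4}$$

Write $Z_v=Z^{\rm in}+Z^{\rm out}$, according to whether the path stays within distance $C_1v$ of its starting point. Since $\log(1+a)\le\sqrt a$,
$$\mathbb E\log\frac{Z_v}{Z^{\rm in}}\le\big(\mathbb EZ^{\rm out}\cdot\mathbb E[1/Z^{\rm in}]\big)^{1/2}\le\Big(e^{\kappa v}\,\frac{\mathbf P({\rm out})}{\mathbf P({\rm in})}\Big)^{1/2}\le1$$
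for a large constant $C_1$. So imposing this restriction changes $V(x)$ by at most $1$ in $L^1$.

For $|x|=C_2v$ with $C_2$ large, the restricted versions of $V(x)$ and $V(0)$ are i.i.d. Therefore (4) gives $\mathbb E|V(0)-\mathbb EV(0)|\le CJ^*(u)$. The gradient bound in (F3) and time reversal give $\mathbb E|V(0)-\log\mathcal Z_{u,u+v}(0,\mathbb R^d)|\le C$. Finally, $D(v)\le CJ^*(u)$. ∎

The hypothesis $F<0$ enters only through the next lemma. Let $Q=[-3,3]^d$.

**Lemma 5.** *(i) There is $c_1>0$ such that every probability density $\rho$ with $\sup_{z\in\mathbb Z^d}\rho(z+Q)\le c_1$ satisfies*
$$\mathbb E\Big[\Big(\int\rho(x)\mathcal Z_{0,1}(x,\mathbb R^d)\,dx\Big)^{-1}\Big]\le e^{F/2}.$$

*(ii) Let $Y_v=\inf_{x,y\in Q}\mathcal Z_{0,v}(x,y)$. For each $L\ge2$ there is a positive integer $v\le C\log L$ with $\mathbb P(Y_v\ge L)\ge cL^{-2}$.*

*Proof.* (i) Write the integral as $e^{-F}Y$. Then $\mathbb EY=1$, and $\mathbb EY^{-2}\le e^{3\kappa}$ by Jensen. The covariance of $\mathcal Z_{0,1}(x,\mathbb R^d)$ and $\mathcal Z_{0,1}(x',\mathbb R^d)$ is bounded and tends to zero as $|x-x'|\to\infty$. Hence $\operatorname{Var}Y\to0$ as $c_1\to0$, uniformly in $\rho$. By Cauchy–Schwarz, $\mathbb EY^{-1}\to1<e^{-F/2}$.

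(ii) Splitting off the first and last unit of time gives $\mathbb EY_v\ge ce^{|F|v}v^{-d/2}$ for $v\ge3$. Fix an integer $v_0$ with $\mathbb EY_{v_0}>3$. Some $r\ge2$ satisfies $\mathbb P(Y_{v_0}\ge r)\ge r^{-2}$, since otherwise $\mathbb EY_{v_0}\le5/2$. The variable $Y_{Nv_0}$ dominates a product of $N$ independent copies of $Y_{v_0}$. Take $N=\lceil\log L/\log r\rceil$. ∎

We call $\rho$ *localized* if $\rho(z+Q)>c_1$ for some $z\in\mathbb Z^d$.

## 3. Records and steps of functions with small range

This section is deterministic, and intervals are intervals of integers. Fix the absolute constants
$$\delta=\frac1{100},\quad K=1000^{100},\quad\varepsilon=\frac1{8K},\quad\theta=\frac\varepsilon K,\quad\eta=\frac{\theta\delta}{10\log K}.$$
For large $n$, put $T=K^n$ and $R=\lceil T^\eta\rceil$. Then $T^\delta=1000^n$, and both $2^n$ and $R$ are at most $T^{\delta/9}$. A *scale* is an integer $k\in[1,n]$.

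Call $f:[1,T]\to\mathbb Z$ *tame* if $f\le R$ everywhere and $f\ge-R$ on at least half of the points. A scale $k$ is *good* for $s$ if
$$s>K^k\quad\text{and}\quad\#\{u\in[s-K^k,s):f(u)>f(s)\}\le\varepsilon K^k.$$
Call $s$ a *near-record* if $|f(s)|\le R$ and all but at most $\delta n$ scales are good for $s$. This property depends only on $f(1),\dots,f(s)$.

**Lemma 6.** *For large $n$, every tame function has at least $T^{1-\delta}$ near-records.*

*Proof.* Organize $[1,T]$ into the tree of $K$-adic intervals. Let $I_k(s)$ be the one of length $K^k$ containing $s$.

Define a probability measure $\nu_I$ on each interval $I$ of the tree by a tournament. On a singleton it is the point mass. Otherwise, choose two children of $I$ independently and uniformly, sample independently from their measures, and keep the point with larger $f$, or the first in case of a tie. Let $\nu$ be the measure at the root. By induction,
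$$\nu(\{s\})\le2^n/T. \tag{5}$$

Fix an integer $a$. For a non-singleton $I$, let $x_I$ be the average of $\nu_{I'}(f\le a)$ over the children $I'$ of $I$. Then $\nu_I(f\le a)=x_I^2$. By induction, $x_I$ is at most the fraction of points of $I$ with $f\le a$. Taking $a=-R-1$ shows that $\nu(f<-R)\le1/4$.

Call a non-singleton $I$ *$a$-heavy* if $x_I\le1-\theta$. Let $g_I(j)$ be the $\nu_I$-probability that $f(s)=a$ and that $s$ lies in at least $j$ $a$-heavy intervals contained in $I$. With $\Phi(x)=\sqrt x-x$, we claim that
$$g_I(j)\le\theta^{-1}(1-\theta/4)^{j-1}\,\Phi\big(\nu_I(f\le a)\big)\qquad(j\ge1). \tag{6}$$

We argue by induction on $|I|$. For singletons the left side is zero. If $I$ is $a$-heavy and $j=1$, then $g_I(1)\le x_I^2\le\Phi(x_I^2)/\theta$.

In the remaining cases, put $j'=j-1$ if $I$ is $a$-heavy, and $j'=j$ otherwise. A winner at level $a$ needs an opponent at level at most $a$. So $g_I(j)$ is at most $2x_I$ times the average of $g_{I'}(j')$ over the children. The induction hypothesis and concavity of $\Phi$ give
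$$g_I(j)\le\theta^{-1}(1-\theta/4)^{j'-1}\,2x_I\Phi(x_I).$$
Now
$$2x\Phi(x)=\Big(1-\frac{1-x}{(1+\sqrt x)^2}\Big)\Phi(x^2).$$
The factor in parentheses is at most $1$, and is at most $1-\theta/4$ when $x\le1-\theta$. This proves (6).

Sum (6) over $|a|\le R$. The $\nu$-probability that $|f(s)|\le R$ and $s$ lies in at least $\delta n/2$ $f(s)$-heavy intervals is $O(Re^{-\theta\delta n/8})$. This tends to zero, because $T^\eta=e^{\theta\delta n/10}$.

Next consider the event that $I_k(s)$ is the leftmost child of $I_{k+1}(s)$ for at least $\delta n/4$ values of $k$. Its uniform probability is at most $2^nK^{-\delta n/4}$. By (5), its $\nu$-probability is at most $4^n1000^{-n/4}$, which tends to zero.

Suppose that $k<n$, that $I_k(s)$ is not leftmost, and that $I_{k+1}(s)$ is not $f(s)$-heavy. Then $[s-K^k,s)\subset I_{k+1}(s)$, and $I_{k+1}(s)$ contains at most $\theta K^{k+1}=\varepsilon K^k$ points with $f>f(s)$. So $k$ is good for $s$.

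Thus the near-records have $\nu$-measure at least $3/4-o(1)$. By (5), there are at least $2^{-n-1}T\ge T^{1-\delta}$ of them. ∎

For $S\subset\mathbb Z$, call $u$ a *near-step* of $S$ if, for all but at most $3\delta n$ scales $k$,
$$\big|[u-K^k,u)\cap S\big|\le\varepsilon K^k\quad\text{and}\quad\big|[u,u+K^k)\setminus S\big|\le3\varepsilon K^k. \tag{7}$$

**Lemma 7.** *Every $S\subset\mathbb Z$ has at most $2^nT^{3\delta}$ near-steps in $[1,T]$.*

*Proof.* There are at most $2^n$ choices for the set of exceptional scales. Fix one. Let $N_k$ be the largest number of near-steps with this exceptional set among $K^k$ consecutive integers. Then $N_0\le1$ and $N_k\le KN_{k-1}$.

If $u<u'\le u+K^k$ both satisfy (7), counting the points of $[u,u')$ inside and outside $S$ gives $u'-u\le4\varepsilon K^k<K^{k-1}$. Hence $N_k\le N_{k-1}$ at every non-exceptional scale. So $N_n\le K^{3\delta n}$. ∎

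## 4. The main estimate

**Proposition 8.** *For all large $t$, we have $J^*(t)\ge t^{\eta/5}$.*

*Proof.* Since $J^*$ is nondecreasing, it suffices to show that $J^*(4T^2)>T^{\eta/2}$ for all large $n$. Suppose instead that
$$J^*(4T^2)\le A:=T^{\eta/2}$$
for infinitely many $n$, and let $n\to\infty$ along these values.

Sample $B$ from $\langle\cdot\rangle_T$. We write "w.h.p." for events whose probability under the joint law of $(\xi,B)$ tends to one. By Lemmas 4 and 2, for integers $0\le u\le2T$ and reals $0\le r<s\le T$,
$$\mathbb E|H_u|\le CA,\qquad\mathbb E\langle|B_s-B_r|^2\rangle_T\le CA(s-r). \tag{8}$$

**Step 1: two tame functions.** Put $\Lambda_s=\log\mathcal Z_{0,s}(0,B_s)$. We show that w.h.p. $\lfloor H\rfloor$ and $\lfloor\Lambda\rfloor$ are tame, and $H_u\le R/2$ for all integers $u\le2T$.

Let $\tau$ be the first integer time with $H_\tau>R/2$. On $\{\tau\le2T\}$, Jensen's inequality in (2) gives $\mathbb E[H_{2T}\mid\mathcal F_\tau]\ge R/2-CA$. Therefore
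$$(R/2-CA)\,\mathbb P(\tau\le2T)\le\mathbb E|H_{2T}|\le CA,$$
and so $\mathbb P(\tau\le2T)\to0$. By (3), w.h.p. $\Lambda_s\le H_{s-1}+2\log T\le R$ for all integers $1\le s\le T$.

For the lower bounds, let $\tilde{\mathcal Z}$ be an independent copy of $\mathcal Z_{0,s}(0,\cdot)$. Then $\langle\tilde{\mathcal Z}(B_s)e^{-\Lambda_s}\rangle_T=e^{\tilde H_T-H_T}$, where $\tilde H_T$ has the law of $H_T$. By Jensen's inequality and (F2),
$$\mathbb E\langle\Lambda_s\rangle_T\ge-J(s)-\frac{m(s,T)}{2s}\ge-CA.$$
Also $\mathbb E\langle\Lambda_s^+\rangle_T\le CA$, by (3) and (8). So $\mathbb E\langle|\Lambda_s|\rangle_T\le CA$. The expected fraction of $s\le T$ at which $H_s$ or $\Lambda_s$ is below $-R$ is thus $O(A/R)=o(1)$.

**Step 2: persistence from a fixed place is rare.** Call a sequence $(x_j)_{j\ge1}$ *persistent* if, for all but at most $\delta n$ scales $k$,
$$\#\{1\le j\le K^k:x_j<T^{-4\delta}\}\le2\varepsilon K^k.$$
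Let $q$ be the probability that $(\mathcal Z_{0,j}(Q,\mathbb R^d))_{j\ge1}$ is persistent. We claim that
$$q\le T^{-1+20\delta}. \tag{9}$$

Put $G=\lceil T^{\delta/2}\rceil$. For an integer $u\in[1,T]$, let $\tau_u$ be the first integer $i\ge u$ such that $\rho_i$ is localized or $i=u+G$. By (2) and Lemma 5(i), the process $\exp(H_u-H_i+|F|(i-u)/2)$, $i\ge u$, stopped at $\tau_u$, is a supermartingale. So, with probability at least $1-T^{-2\delta}$,
$$H_{\tau_u}\ge H_u+\tfrac12|F|(\tau_u-u)-2\delta\log T. \tag{10}$$

Call $u$ *ready* if it is a near-record of $\lfloor H\rfloor$, (10) holds, and $\rho_{\tau_u}$ is localized. This event belongs to $\mathcal F_{\tau_u}$.

On the event of Step 1, a near-record satisfying (10) has $\tau_u-u\le C(R+\log T)<G$, and is therefore ready. By Lemma 6 and Markov's inequality, w.h.p. at least $T^{1-\delta}/2$ times are ready.

Condition on $\mathcal F_{\tau_u}$, with $u$ ready. Choose $z\in\mathbb Z^d$ measurably with $\rho_{\tau_u}(z+Q)>c_1$. Take $v$ from Lemma 5(ii) with $L=T^{7\delta}$, and put $u'=\tau_u+v$. By (F1), the following two events hold together with conditional probability at least $cT^{-14\delta}q$:

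- $\mathcal Z_{\tau_u,u'}(x,y)\ge T^{7\delta}$ for all $x,y\in z+Q$;
- the sequence $x_j=\mathcal Z_{u',u'+j}(z+Q,\mathbb R^d)$ is persistent.

When they do, $e^{H_{u'+j}}\ge c_1T^{5\delta}x_j\,e^{H_u}$. Hence $H_{u'+j}\ge H_u+1$ whenever $x_j\ge T^{-4\delta}$.

Let $S_a=\{i\ge1:\lfloor H_i\rfloor>a\}$ and take $a=\lfloor H_u\rfloor$, so that $|a|\le R$. The first inequality in (7) holds for $S_a$ at every good scale of $u$. The second holds at every scale $k\ge\delta n$ that is not exceptional for persistence, because $u'-u+1\le2G\le\varepsilon K^k$. So $u$ is a near-step of $S_a$.

Summing over $u$ and applying Lemma 7 to each $S_a$, we obtain
$$cT^{1-15\delta}q\le(2R+1)\,2^nT^{3\delta}\le T^{4\delta}.$$
This proves (9).

**Step 3: the polymer often sees persistence behind it.** For an integer $s$, let $\mathcal E(s,y)$ be the event that $(\mathcal Z_{s-j,s}(\mathbb R^d,y+Q))_{j\ge1}$ is persistent. It belongs to $\mathcal F_s$, and has probability $q$ by time reversal.

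We first compare points with balls. Let $\mathbb B$ be the unit ball. By (F4) and a union bound over pairs of unit cubes, w.h.p.
$$W_s(x,y)^{\pm1}\le T^{\delta/3}(1+|x-y|)$$
for all integers $1\le s\le T$, all $|y|\le T+1$ and all $x$. Also
$$\int_{y+\mathbb B}p_1(y'-x)\,dy'\ge c(1+|x-y|)^2p_1(y-x).$$
Together with Chapman–Kolmogorov, these bounds show that w.h.p.
$$\mathcal Z_{u,s}(\mathbb R^d,y)\le T^\delta\,\mathcal Z_{u,s}(\mathbb R^d,y+\mathbb B) \tag{11}$$
for all integers $1\le u<s\le T$ and all $|y|\le T$.

For integers $1\le u<s<T$, set
$$V_{u,s}=\frac{e^{\Lambda_s-\Lambda_u}}{\mathcal Z_{u,s}(\mathbb R^d,B_s)}.$$
The density of $(B_u,B_s)$ is $e^{-H_T}\mathcal Z_{0,u}(0,x)\mathcal Z_{u,s}(x,y)\mathcal Z_{s,T}(y,\mathbb R^d)$. Integrating first in $x$ gives $\langle V_{u,s}\rangle_T=1$.

Put $\ell=T^{1/2+\delta}$ and $\lambda=T^{-2\delta}$. Call an integer $s\in[1,T-1]$ *regular* if:

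- $|B_s|\le\ell$;
- $|B_r-B_s|\le1$ for a set of $r\in[s,s+\lambda]$ of measure at least $\lambda/2$;
- for every scale with $K^k<s$, at most $\varepsilon K^k$ integers $u\in[s-K^k,s)$ have $V_{u,s}>T^{2\delta}$.

By (8) and Markov's inequality, a given $s$ fails to be regular with probability at most $C(A+n)T^{-2\delta}=o(T^{-\delta})$. By Step 1 and Lemma 6, w.h.p. $\lfloor\Lambda\rfloor$ has at least $T^{1-\delta}/2$ regular near-records.

Let $s$ be one of them, and let $|y-B_s|\le2$, so that $B_s+\mathbb B\subset y+Q$. At each good scale $k$, all but at most $2\varepsilon K^k$ integers $u\in[s-K^k,s)$ satisfy both $\Lambda_s-\Lambda_u\ge-1$ and $V_{u,s}\le T^{2\delta}$. For these $u$, (11) gives
$$\mathcal Z_{u,s}(\mathbb R^d,y+Q)\ge e^{-1}T^{-3\delta}\ge T^{-4\delta}.$$
Thus $\mathcal E(s,y)$ holds for every $y$ within distance $2$ of $B_s$.

**Step 4: the conditional Cameron–Martin shift.** Define
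$$\psi(r,y)=\sum_{s=1}^{T-1}\mathbf 1_{(s,s+\lambda]}(r)\,\mathbf 1_{|y|\le\ell+2}\,\mathbf 1_{\mathcal E(s,y)},\qquad\Psi(B)=\int_0^T\!\!\int\varphi(B_r-y)\psi(r,y)\,dy\,dr.$$
The field $\psi$ is bounded, compactly supported and predictable. By Step 3, w.h.p. $\Psi\ge\lambda T^{1-\delta}/4$. Since $\Psi\ge0$, it follows that w.h.p.
$$\langle\Psi\rangle_T\ge T^{0.97}/8.$$
By (9) and $d\le3$,
$$\mathbb E\|\psi\|_2^2\le CT\lambda\ell^dq\le CT^{3/2+21\delta}=CT^{1.71}.$$

Let $\gamma=T^{-0.9}$, and let $H_T'$ be $H_T$ computed from the noise $\xi+\gamma\psi$. Then, w.h.p.,
$$H_T'-H_T=\log\langle e^{\beta\gamma\Psi}\rangle_T\ge\beta\gamma\langle\Psi\rangle_T\ge cT^{0.07}. \tag{12}$$

By Girsanov's theorem, $\xi+\gamma\psi$ is white noise under
$$d\mathbb P'=\exp\Big(-\gamma\int\psi\,d\xi-\tfrac12\gamma^2\|\psi\|_2^2\Big)\,d\mathbb P.$$
The relative entropy of $\mathbb P$ with respect to $\mathbb P'$ is $\frac12\gamma^2\mathbb E\|\psi\|_2^2=O(T^{-0.09})$. By Pinsker's inequality, the total variation distance between the $\mathbb P$-laws of $H_T'$ and $H_T$ tends to zero.

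So (8) implies that w.h.p. both $|H_T|$ and $|H_T'|$ are at most $R\le T^{0.01}$. This contradicts (12). ∎

## 5. Proof of Theorem 1

Proposition 8 concerns a running maximum. To obtain (a) and (b) at every large time, we need $D$ to vary slowly.

**Lemma 9.** *For $t\ge2$, we have $D(t)+|J(t)|\le Ct^{3/4}$ and $|D'(t)|\le Ct^{-1/8}$.*

*Proof.* Lemma 2 and (F3) give
$$m(s,u)\le Cu^{3/2}\qquad(s\le u,\ u\ge1). \tag{13}$$
Lemma 3 with $v=u$ and $w=u^{3/4}$ therefore gives
$$J(u+w)+D(u+w)\le D(2u)+Cu^{3/4}.$$
Since $D\le J+C$ and $D$ is Lipschitz, $2D(u)\le D(2u)+Cu^{3/4}$. Iterating and using $D(u)=o(u)$ yields $D(u)\le Cu^{3/4}$. The same display then bounds $J$ from above, and $J\ge-C$.

For the derivative, we realize all times $t$ as chaoses on one path space. By Brownian scaling, $\log Z_t+\kappa t/2$ has the law of $\log\mathbf E_0e^{Y_t}$, where
$$Y_t(B)=\int_0^1\!\!\int f_t(B_r-y)\,\xi(dr,dy),\qquad f_t(x)=\beta t^{1/2+d/4}\varphi(\sqrt t\,x).$$
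We have $\|\partial_t^jf_t\|_2=C_jt^{1/2-j}$. The variances of $Y_t$ and its derivatives do not depend on the path, so we may differentiate under the expectations.

Write $\langle\cdot\rangle$ for the Gibbs average with weight $e^{Y_t}$, and use dots for $t$-derivatives. Gaussian integration by parts gives the second inequality in
$$-D''(t)=\mathbb E\big[\langle\dot Y_t^2\rangle-\langle\dot Y_t\rangle^2+\langle\ddot Y_t\rangle\big]\ge\mathbb E\langle\ddot Y_t\rangle\ge-2\|\ddot f_t\|_2\|f_t\|_2\ge-C/t.$$
With $L=t^{7/8}/2$, it follows that
$$0\le D(t\pm L)\le D(t)\pm LD'(t)+CL^2/t.$$
Hence $|D'(t)|\le D(t)/L+CL/t\le Ct^{-1/8}$. ∎

Put $\alpha=\eta/10$, so that $J^*(t)\ge t^{2\alpha}$ for large $t$. Fix $M\ge2$ with $2^{-1/4}+2M^{-\alpha}<1$. In particular, $M^\alpha>2$. We prove the theorem with $\chi_0=\alpha/10$.

**Parts (a) and (b).** Fix a large $t$ and let $A=1+\sup_{1\le s\le t}m(s,t)/s$. For $M\le r\le t^{1/8}$, apply Lemma 3 with $w=r/M$, $u=r-w$ and $v=t-u$. Lemma 9 gives $|D(t)-D(v+w)|\le C$. Therefore
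$$J(r)\le2J(r/M)+MA+C.$$
Iterating at most $\log_Mr$ times gives $J(r)\le CAr^\alpha$. Thus
$$t^{\alpha/4}\le J^*(t^{1/8})\le CAt^{\alpha/8}.$$
So $A\ge ct^{\alpha/8}$, which proves (b). By Lemma 2, $A\le C(1+\sigma(t))$, which proves (a).

**Part (c).** Now let
$$A=1+\sup_{1\le u\le t}\,\sup_{s\le u}\frac{m(s,u)}u,\qquad\omega(r)=Ar^\alpha+t^{-1/4}r^{3/4}.$$
Then $m(s,u)\le Cu\,\omega(u)$ for all $u\ge1$ and $s\le u$, where we use (13) when $u>t$. By Lemma 9,
$$N=\sup_{r\ge1}\frac{\max\{J(r),2D(r)\}}{\omega(r)}<\infty.$$

For $r\ge M$, apply Lemma 3 with $w=r/M$ and $u=v=r-w$. Since $0\le D\le J+C$,
$$\max\{J(r),2D(r)\}\le D(2u)+2J(r/M)+C\omega(r)\le\big[(2^{-1/4}+2M^{-\alpha})N+C\big]\,\omega(r).$$
Here we used $\omega(2r)\le2^{3/4}\omega(r)$ and $\omega(r/M)\le M^{-\alpha}\omega(r)$. The values $r\in[1,M]$ contribute at most $C$ to $N$. By the choice of $M$, we conclude that $N\le C$, uniformly in $t$.

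Hence $t^{2\alpha/3}\le J^*(t^{1/3})\le CAt^{\alpha/3}$, so $A\ge ct^{\alpha/3}$. This gives the time $u$ in (c). By (13), these times tend to infinity with $t$. They satisfy $\sup_{s\le u}m(s,u)\ge u^{1+\chi_0}$, which gives the bound on $\zeta$. ∎

## Appendix: negativity of the free energy

We show that $F<0$ when $\beta$ is large, and for every $\beta>0$ when $d=2$. This is the fractional moment argument of Lacoin [L1], transcribed to our model for completeness.

Tile $\mathbb R^d$ by cubes $C_z$, $z\in\mathbb Z^d$, of side $\sqrt\tau$, with $0\in C_0$. For a probability measure $\nu$ on $C_0$, let $Z(\nu,E)=\mathbf E_\nu[e^{X_{0,\tau}};B_\tau\in E]$. Decomposing according to the cubes visited at multiples of $\tau$ gives
$$\mathbb EZ_{N\tau}^{1/2}\le S^N,\qquad S=\sum_z\sup_\nu\mathbb EZ(\nu,C_z)^{1/2}.$$
So $S<1$ implies $F<0$. By Jensen's inequality, the terms of $S$ are at most $Ce^{-c|z|^2}$, uniformly in $\tau$ and $\beta$. It therefore suffices to make $\sup_\nu\mathbb EZ(\nu,\mathbb R^d)^{1/2}$ arbitrarily small.

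Let $g(r,y)=\beta\varphi(B_r-y)\mathbf 1_{[0,\tau]}(r)$, where $B$ is an independent Brownian motion started from $\nu$. For any event $\mathcal A$, Cauchy–Schwarz and the Cameron–Martin formula give
$$\mathbb EZ(\nu,\mathbb R^d)^{1/2}\le\mathbb P(\xi\in\mathcal A)^{1/2}+(\mathbb P\otimes\mathbf P_\nu)(\xi+g\notin\mathcal A)^{1/2}.$$

*Large $\beta$.* Take $\tau=1$ and $\mathcal A=\{\xi([0,1]\times\{|y|\le L\})>\beta/2\}$. Both terms vanish, uniformly in $\nu$, as $\beta\to\infty$ and then $L\to\infty$.

*Dimension two.* Let $U$ be the double Itô integral, over $[0,\tau]\times\{|y|\le L\sqrt\tau\}$, of the kernel
$$(r'-r)^{-1}\,\mathbf 1\big\{1\le r'-r\le\sqrt\tau,\ |y'-y|\le3\sqrt{r'-r}\big\}.$$
Then $\mathbb EU^2\le CL^2\tau^2\log\tau$. The shift by $g$ turns $U$ into $U+U_1+U_0$. Given $B$, the term $U_1$ is a centered Gaussian with variance at most $C\tau(\int_1^{\sqrt\tau}s^{-1/2}ds)^2\le C\tau^{3/2}$. If $B$ stays in the ball of radius $L\sqrt\tau-1$, then
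$$U_0\ge\beta^2\int_0^{\tau-\sqrt\tau}\!\!\int_1^{\sqrt\tau}\mathbf 1\{|B_{r+s}-B_r|\le\sqrt s\}\,\frac{ds}s\,dr.$$
The right side has mean at least $c\tau\log\tau$. Its variance is $O(\tau^{3/2}\log^2\tau)$, because the inner integral has range of dependence $\sqrt\tau$ in $r$.

Take $\mathcal A=\{U>\tau(\log\tau)^{3/4}\}$. Both terms vanish, uniformly in $\nu$, as $\tau\to\infty$ and then $L\to\infty$. ∎
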